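\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{conjec}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{rem}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}

\title[Primitive points on CM elliptic curves]{Primitive points on elliptic
curves with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational point $P$ on an elliptic curve $E/\Q$ is primitive modulo $p$ if it
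generates $E(\F_p)$. Lang and Trotter conjectured an analogue of Artin's
primitive root conjecture for such points. Without assuming the generalized
Riemann hypothesis, we prove that if $E$ has complex multiplication by the
integers of $K$ and $E(K)$ is torsion-free, then every point of infinite order
is primitive for a positive proportion of primes. We also show that a positive
proportion of primes $p$ have Fibonacci entry point $p+1$. The proofs combine
Galois theory, a recent zero-free half-plane for Dedekind zeta functions, and a
bilinear estimate obtained from the matrix Chernoff inequality.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $E/\Q$ be an elliptic curve and let $P\in E(\Q)$ have infinite order. For a
prime $p$ of good reduction, let $i(p)$ be the index in $E(\F_p)$ of the
subgroup generated by $P$. We call $P$ \emph{primitive} modulo $p$ if $i(p)=1$.
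For example, the point $(3,5)$ on $y^2=x^3-2$ is primitive modulo $7$, since
$\#E(\F_7)=7$. Modulo $5$ it has order $2$, and $i(5)=3$.

For the multiplicative group, the question of how often a point is primitive is
Artin's conjecture. Hooley \cite{Hooley} answered it in 1967 under the
generalized Riemann hypothesis (GRH). In 1977, Lang and Trotter proposed the
following analogue.

\begin{conjec}[\cite{LT}]
\label{LTconj}
Let $\delta(n)$ be the density of primes for which $i(p)$ is coprime to $n$.
Then the primes with $i(p)=1$ have density $\inf_n\delta(n)$.
\end{conjec}

In 1986, Gupta and Murty \cite{GM} treated curves with complex multiplication
(CM) by the integers of a field $K$. Assuming GRH, they found the density of
primes that split in $K$ and have $i(p)=1$, and showed that it is positive if
$2$ and $3$ are inert in $K$ or $K=\Q(\sqrt{-11})$. Their unconditional results
replace $P$ by a subgroup of rank at least $6$. In 2026, OpenAI \cite{OAartin}
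proved that every integer other than $-1$ or a square is a primitive root for
$\gg x/(\log x)^2$ primes up to $x$. That proof needs to control the
factorization of $p-1$, and it does not apply to $\#E(\F_p)$. To our knowledge,
no particular point on an elliptic curve over $\Q$ has been shown to be
primitive infinitely often without GRH.

Our main result is the following.

\begin{thm}
\label{main}
Suppose that $E/\Q$ has CM by the ring of integers of $K=\Q(\sqrt{-D})$, with
$D$ squarefree, and that $P\in E(\Q)$ has infinite order. The primes with
$i(p)=1$ have positive lower density in each of the following cases.
\begin{enumerate}
\item The group $E(K)$ is torsion-free.
\item We have $D\in\{1,2,7\}$, $E:y^2=x^3+Ax^2+Bx$ and $P=(x_0,y_0)$, and none of
$A^2-4B$, $x_0$, $-D(A^2-4B)x_0$ is a square or $-3$ times a square.
\end{enumerate}
With no further hypothesis, the primes with $i(p)\le6$ have positive lower
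density.
\end{thm}

Case (1) includes every curve with $D\in\{11,19,43,67,163\}$, and so it removes
GRH from the positivity result of Gupta and Murty quoted above. It also includes
$y^2=x^3+B$ whenever $B$ is not a cube and neither $B$ nor $-3B$ is a square.
Thus $(3,5)$ generates the group of points of $y^2=x^3-2$ modulo $\gg x/\log x$
primes $p\le x$. Case (2) gives the same conclusion for $(2,2)$ on $y^2=x^3-2x$.
This is the order of magnitude predicted by Conjecture~\ref{LTconj}. We do not
prove that the density exists, and we say nothing about curves without CM.

To prove Theorem~\ref{main}, we use the fact that $\#E(\F_p)$ is $p+1$ if $p$ is
inert in $K$, and is the norm of $\pi-1$, for a suitable prime $\pi\mid p$, if
$p$ splits. In Lemma~\ref{primes} we find a positive proportion of primes for
which this order is a small number times one large prime. The large prime rarely
divides $i(p)$, by a height argument. If a small prime $\ell$ divides $i(p)$,
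then Frobenius fixes many preimages of $P$ under multiplication by $\ell$. We
show that this is rare using the zero-free half-plane for Dedekind zeta
functions proved in the 2026 preprints of Cureton and Thorner \cite{CT} and Liu
\cite{Liu}. This is the only recent result that we use. The division into small
and large primes follows \cite{Hooley}, \cite{GM} and \cite{OAartin}.

The same argument applies to the torus $x^2-5y^2=1$. Let $Z(p)$ be the least
$n\ge1$ for which $p$ divides the Fibonacci number $F_n$. Always $Z(p)\le p+1$.
That equality holds infinitely often has been known only under GRH (see
\cite{Roskam}).

\begin{thm}
\label{fib}
The primes with $Z(p)=p+1$ have positive lower density.
\end{thm}

Most of our work goes into a bilinear estimate, Theorem~\ref{bilinear}. Its
model is Theorem 3.1 of \cite{OApd}, which concerns $p-1$ over $\Z$ and has
roots in the work of Helfgott and Radziwi\l\l\ \cite{HR}. From \cite{OApd} we
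take the passage to a determinant equation, the padding by auxiliary primes, the
subtraction of major arcs, the removal of thin lattices, and the model of random
lines modulo primes. We need both signs of the shift, and we need imaginary
quadratic rings, so we give a full proof. In place of the long trace expansion
of \cite{OApd}, we single out one prime at each vertex and apply the matrix
Chernoff inequality, as in the theory of random submatrices \cite{RV}.

The paper is organized as follows. Section~\ref{back} collects the results that
we quote. In Section~\ref{det} we reduce the bilinear estimate to a bound for a
matrix, and in Section~\ref{random} we prove that bound. Section~\ref{galois}
treats the Galois action on torsion points and on preimages of $P$. In
Section~\ref{density} we count primes and prove Theorems~\ref{main}
and~\ref{fib}.

\section{Background}
\label{back}

Let $\OO$ be $\Z$ or the ring of integers of an imaginary quadratic field of
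class number one. Let $d\in\{1,2\}$ be its rank, and let $K_\infty$ be $\R$ or
$\C$ accordingly. \emph{For $z\in K_\infty$ we write $|z|$ for the $d$th power
of the usual absolute value.} Thus $|n|$ is the norm of $n\in\OO$, and $\OO$ has
$O(1+y)$ elements with $|n|\le y$. Absolute values of sums and of matrix entries
have their usual meaning. The functions $\mu$, $\Lambda$ and $\varphi$ are
defined on elements through the ideals they generate. A vector in $\OO^2$ is
\emph{primitive} if its coordinates are coprime. We put $e(t)=e^{2\pi it}$.
Throughout, $x$ is large and $L=\log x$.

We start with the zero-free half-plane. Liu's boundary is in fact below $7/8$.

\begin{thm}[\cite{CT}; \cite{Liu}, Main theorem]
\label{zerofree}
The Dedekind zeta function of a number field has no zeros with
${\rm Re}(s)>31/32$.
\end{thm}

Suppose that a number field has degree $n$ and that the logarithm of its
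absolute discriminant is $O(n\log X)$. By Theorem~\ref{zerofree} and the
smoothed explicit formula (\cite{IK}, Chapter 5), the number of its prime ideals
of norm at most $X$ is
\begin{equation}
\label{pit}
\ll X/\log X+nX^{31/32}.
\end{equation}

We also use Vaughan's identity, the fundamental lemma of the sieve \cite{IK},
and the Bombieri--Vinogradov theorem, which for $d=2$ is due to Huxley
\cite{Huxley}. It states that for every $B$,
\[
\sum_{0<|l|\le y^{0.49}}\ \max_{(r,l)=1}\ \max_{y'\le y}\
\biggl|\sum_{\substack{|q|\le y'\\ q\equiv r\ (l)}}\log|q|
-\frac{\gamma_0y'}{\varphi(l)}\biggr|\ll\frac{y}{(\log y)^B}.
\]
Here $q$ runs over prime elements, positive ones if $d=1$, and $\gamma_0>0$
depends only on $\OO$.

The characters of $K_\infty^\times$ are $\chi(re^{i\theta})=r^{it}e^{ij\theta}$,
with $j\in\{0,1\}$ if $d=1$. We put $\|\chi\|=|t|+|j|$, and $d\chi$ means
integration over $t$ and summation over $j$. A set of characters is
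\emph{separated} if $\|\chi\overline{\chi'}\|\ge1$ for distinct members. The
mean value theorem says that for $T\ge y^{1/d}$,
\begin{equation}
\label{mvt}
\int_{\|\chi\|\le T}\Bigl|\sum_{0<|n|\le y}c_n\chi(n)\Bigr|^2d\chi
\ll T^d\sum|c_n|^2.
\end{equation}
This is the large sieve for the points $\log n$, which are $\gg y^{-1/d}$ apart.
The same bound, with an extra factor $\log 2y$, holds for a sum over a separated
set. Next, let $\omega$ be a fixed smooth function with compact support in
$(0,\infty)$. Mellin inversion and the subconvexity bound for Hecke
$L$-functions (\cite{MV}, Theorem 1.1) give a $\delta\in(0,1/4)$ such that
\begin{equation}
\label{subconvex}
\sum_n\omega(|n|/y)\chi(n)\ll y(1+\|\chi\|)^{-3}
+y^{1/2}(1+\|\chi\|)^{d(1/4-\delta)}.
\end{equation}

Let $W$ be a fixed power of $L$. Call $n\in\OO$ \emph{rough} if it has no prime
factor of norm at most $W$, and let $\rho$ be the indicator function of the
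rough elements. A \emph{sector} is a subset of $K_\infty^\times$ on which the
norm and the argument each range over an interval.

\begin{lem}
\label{twist}
Fix $B>0$, and let $x^{1/6}\le y\le x^2$ and $\|\chi\|\le x^2$. Let $n$ run over
one residue class modulo a positive integer at most $L^B$, within a sector
contained in $|n|\le y$. Then
\[
\sum\rho(n)\mu(n)\chi(n)\ll yL^{-B},\qquad
\sum\rho(n)\Lambda(n)\chi(n)\ll yL^{-B}+\frac{y}{1+\|\chi\|}.
\]
\end{lem}
\begin{proof}
We may assume that the class is reduced. Expand it in characters, and
approximate the condition on the argument by a trigonometric polynomial of
degree $L^{O(1)}$. This leaves Hecke characters with modulus of norm
$q=L^{O(1)}$, and with frequency and height at most $T=x^3$. By the theorem of
Vinogradov and Korobov, extended to Hecke characters by Coleman (\cite{Coleman},
Theorem 2), their $L$-functions have no zeros in
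\[
{\rm Re}(s)\ge1-c/\max\bigl(\log q,\ (\log T)^{2/3}(\log\log T)^{1/3}\bigr),
\]
apart from a possible real zero of a real character. With Siegel's theorem,
there are no zeros in ${\rm Re}(s)\ge1-L^{-7/10}$. The usual contour argument
gives the second bound, whose last term comes from the pole of the zeta
function. It also bounds the reciprocals of these $L$-functions by $L^{O(1)}$ in
${\rm Re}(s)\ge1-L^{-4/5}$. There the Euler factors at primes of norm at most
$W$ contribute $O(L)$, and Perron's formula gives the first bound.
\end{proof}

For a matrix, $\|\cdot\|$ denotes the operator norm. Schur's test says that its
square is at most the largest absolute row sum times the largest absolute column
sum. We need the following form of the matrix Chernoff inequality.

\begin{thm}[\cite{Tropp}, Theorem 1.1]
\label{chernoff}
Let $X_i$ be independent positive semidefinite $n\times n$ random matrices with
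$\|X_i\|\le b$. For $t>0$, the probability that
$\|\sum X_i\|>6\|\sum\mathbb{E}X_i\|+tb$ is at most $n2^{-t}$.
\end{thm}

Finally, we record a fact from the geometry of numbers.

\begin{lem}
\label{lattice}
Let $\cL$ be a free $\OO$-module of rank $2$, and let
$\ell_1,\ell_2:\cL\to K_\infty$ be linear forms whose determinant on a basis has
absolute value $1/T$. Put $\|y\|=\max|\ell_i(y)|$, and let $\lambda$ be the
least value of $\|y\|$ for $y\ne0$. Then $\lambda\ll T^{-1/2}$, and $\cL$ has a
basis in which all $y$ with $\|y\|\ll1$ have coordinates $|y_1|\ll1/\lambda$ and
$|y_2|\ll\lambda T$. At most $O(1+T)$ of these $y$ are primitive.
\end{lem}
\begin{proof}
The bound on $\lambda$ is Minkowski's theorem. Embed $\cL$ in $K_\infty^2$ by
$(\ell_1,\ell_2)$. Extend a shortest vector $e_1$ to a basis $e_1,e_2$ for which
the orthogonal projection of $e_2$ on the line of $e_1$ is a bounded multiple of
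$e_1$. The determinant of $e_1$ and $y$ gives $|y_2|\ll\lambda T$, and
projection gives $|y_1|\ll1/\lambda+|y_2|\ll1/\lambda$. There are $O(1)$
primitive vectors with $y_2=0$, and $O((1+1/\lambda)\lambda T)$ vectors with
$y_2\ne0$.
\end{proof}

\section{Connection between bilinear sums and determinants}
\label{det}

In this section we state the bilinear estimate, dispose of its major arcs, and
express what remains through a matrix indexed by primitive vectors.

Fix $a\in\{\pm1\}$ and a positive multiple $m$ of $6$. Put
\[
J=400,\qquad Q=L^{10^8},\qquad W=L^{2C},
\]
where $C$ is a sufficiently large constant. An exponent $O(1)$ on $Q$ will never
depend on $C$. A \emph{scale} is a choice of powers of two $Y_1,\dots,Y_J,U$
with
\[
L^{100i}\le Y_i\le L^{100i+1},\qquad L^C\le U\le L^{C+1}.
\]
Given a scale, let $\cY_i$ be the set of $\varpi\equiv1\pmod m$ whose norm is a
prime in $(Y_i,2Y_i]$, with $\varpi>0$ if $d=1$ and ${\rm Im}(\varpi)>0$ if
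$d=2$. Define $\cU$ in the same way from $U$. These primes have distinct norms,
and $\#\cY_i\asymp Y_i/\log L$ and $\#\cU\asymp U/\log L$. Let $\cS$ be the set
of products of one prime from each $\cY_i$, and put
\[
\cK=\{su:s\in\cS,\ u\in\cU\},\qquad S=Y_1\cdots Y_J,\qquad G=x/(SU).
\]
Note that $S^4\le Q$.

The two functions in the bilinear part of Vaughan's identity are
\[
\alpha(n)=\rho(n)\mu(n)1_{|n|>x^{1/5}},\qquad
\beta(n)=\rho(n)\sum_{(l)\mid n,\ |l|>x^{1/5}}\Lambda(l).
\]
Let $x^{1/5}/2\le M_1\le M_2$ with $M_1M_2\asymp x$. Let $f_1,f_2$ be
$\alpha,\beta$ in either order, with $f_i$ restricted to $M_i<|n|\le2M_i$. Put
$g(n)=\sum_{n_1n_2=n}f_1(n_1)f_2(n_2)$.

\begin{thm}
\label{bilinear}
Uniformly in the scale and in $M_1,M_2$, we have
\[
\sum_{t\in\OO}\Bigl|\sum_{k\in\cK}g(kt+a)\Bigr|^2\ll G(\#\cK)^2L^{-20}.
\]
\end{thm}

The proof will be finished at the end of Section~\ref{random}. Define $g^+$ as
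we defined $g$, with $|f_i|$ in place of $f_i$. Since $f_i\ll L$, the function
$(g^+)^2$ is $\ll L^4$ times the four-fold divisor function. Summing over the
largest of the four factors first, we get
\begin{equation}
\label{trivial}
\sum_ng^+(n)^2\ll xL^7,\qquad \sum_tg^+(kt+a)^2\ll GL^7\quad(k\in\cK).
\end{equation}
Expand the square in Theorem~\ref{bilinear}. A proportion $O(L^{-99})$ of the
pairs $k,k'$ have a common factor, and by \eqref{trivial} we may discard them.
For coprime $k,k'$, we have $n=k't+a$ and $n'=kt+a$ for some $t$ exactly when
\[
\Delta:=k(n-a)-k'(n'-a)
\]
vanishes. For a function $F$ on $\OO$, put
\[
\Sigma(F)=\sum_{(k,k')=1}\ \sum_{n,n'}g(n)g(n')F(\Delta).
\]
We must bound $\Sigma(1_0)$, where $1_0$ is the indicator function of $0$.

Fix a smooth even function $\phi$ on $\R$ with support in $[-1,1]$ and integral
$1$. Let $\Delta_1,\dots,\Delta_d$ be the coordinates of $\Delta$ in a fixed
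$\Z$-basis of $\OO$ that begins with $1$. With $H=(SU)^{1/d}/Q^2$, define
\[
w(\Delta)=\prod_{i=1}^d\Bigl(\frac1H\phi\Bigl(\frac{\Delta_i}H\Bigr)
\sum_be(b\Delta_i)\Bigr),\qquad \kappa=1_0-w,
\]
where $b$ runs over the fractions modulo $1$ of denominator at most $Q$. Both
functions are supported on $|\Delta|\ll SU$, and $w\ll Q^8/(SU)$. Write
$\kappa(\Delta)=\int\widehat\kappa(\theta)e(\theta\cdot\Delta)\,d\theta$, with
$\theta\in(\R/\Z)^d$. Call $\theta$ \emph{major} if each $\theta_i$ is within
$Q/(SU)^{1/d}$ of one of the fractions $b$. These fractions are $Q^{-2}$ apart,
so Poisson summation gives
\begin{equation}
\label{kappa}
\widehat\kappa(\theta)\ll1\ \text{ for all }\theta,\qquad
\widehat\kappa(\theta)\ll1/Q\ \text{ for major }\theta.
\end{equation}

We first deal with $w$. The treatment of large values in the next proof follows
Matom\"aki and Radziwi\l\l\ \cite{MR}.

\begin{lem}
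\label{major}
We have $\Sigma(w)\ll G(\#\cK)^2L^{-20}$.
\end{lem}
\begin{proof}
Write $k=su$, $k'=s'u'$, $n=n_1n_2$ and $n'=n_1'n_2'$. For fixed $k,k'$, the
condition $|\Delta|\ll SU$ allows $O(1)$ values of $n'$ for each $n$, and
conversely. By \eqref{trivial}, each pair $k,k'$ contributes $O(GQ^8L^7)$, even
with absolute values. So we may restore the terms with $u=u'$.

Fix $s,s'$. The function $w$ is a sum of at most $Q^4$ terms
$H^{-d}\Phi(\Delta/H)\psi(\Delta)$, where $\Phi$ is a fixed smooth function of
compact support and $\psi$ is an additive character of order at most $Q^2$. Fix
one term. Split each of $u,n_1,n_2,u',n_1',n_2'$ into residue classes modulo the
order of $\psi$, and into sectors of relative Euclidean diameter $Q^{-20}$. This
gives $Q^{O(1)}$ pieces, and $\psi(\Delta)$ is constant on each. Let $v_0$ and
$\Delta_0$ be the values of $kn$ and $a(k-k')$ at one point of a piece. For $r$
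near $1$ put $\Psi(r)=\Phi((v_0\log r-\Delta_0)/H)$, and extend $\Psi$ by zero.
On the piece,
\[
\Phi(\Delta/H)=\Psi(kn/k'n')+O\bigl(Q^{-18}1_{|\Delta|\ll SU}\bigr).
\]
The errors contribute $O(G(\#\cK)^2Q^{-10}L^7)$ in all.

The Fourier transform of $\Psi$ on $K_\infty^\times$ is
$\ll H^d(SUx)^{-1}(1+\|\chi\|/T_0)^{-10}$, where $T_0=Q^2x^{1/d}$. Let
$A_0(\chi)=\sum\chi(u)$ and $A_i(\chi)=\sum f_i(n_i)\chi(n_i)$, with the
variables restricted as in the piece. Put $\eta=\delta/4$. We claim that
\begin{equation}
\label{claim}
\int(1+\|\chi\|/T_0)^{-10}|A_0A_1A_2|^2\,d\chi\ll U^{2-2\eta}x^2Q^5.
\end{equation}
Given this, Fourier inversion and Cauchy's inequality show that each pair $s,s'$
contributes $GU^{2-2\eta}Q^{O(1)}$, which suffices when $C$ is large.

By \eqref{mvt} and \eqref{trivial},
$\int_{\|\chi\|\le T}|A_1A_2|^2\ll T^dxL^7$ for $T\ge T_0$. This handles the
$\chi$ with $\|\chi\|>UT_0$, and those with $|A_0(\chi)|\le U^{1-\eta}$. Let
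$\mathcal E$ be the remaining set, and let $\mathcal T\subset\mathcal E$ be
separated. Take the least $j$ with $U^j\ge(UT_0)^d$. The discrete form of
\eqref{mvt}, applied to $A_0^j$, gives
\[
\#\mathcal T\ll2^jj!\,U^{2\eta j}L\le x^{2\eta+1/C+o(1)}\le x^{3\eta}.
\]
Now take $\omega\ge0$ with $\omega\ge1$ on $[1,2]$. By duality and
\eqref{subconvex},
\begin{align*}
\sum_{\chi\in\mathcal T}|A_2(\chi)|^2
&\ll M_2L^2\max_{\chi\in\mathcal T}\sum_{\chi'\in\mathcal T}
\Bigl|\sum_n\omega(|n|/M_2)\chi\overline{\chi'}(n)\Bigr|\\
&\ll M_2L^2\bigl(M_2+M_2^{1/2}x^{1/4-\eta+o(1)}\bigr)\ll M_2^2L^2,
\end{align*}
since $M_2\gg x^{1/2}$. Hence $\int_{\mathcal E}|A_2|^2\ll M_2^2L^2$.

Let $B$ be large. If $f_1$ comes from $\alpha$, then $A_1\ll M_1L^{-B}$ on
$\mathcal E$ by Lemma~\ref{twist}. Suppose that $f_1$ comes from $\beta$. For
$\|\chi\|\ge L^B$ we fix the cofactor of $l$ in the definition of $\beta$, apply
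Lemma~\ref{twist} to the sum over $l$, and get $A_1\ll M_1L^{1-B}$. The $\chi$
with $\|\chi\|<L^B$ have measure $O(L^{2B})$, and for them
$A_2\ll M_2L^{-2B}$. In every case $\mathcal E$ contributes
$O(U^2x^2L^{4-2B})$. This proves \eqref{claim}.
\end{proof}

It remains to bound $\Sigma(\kappa)$. A sum over $u\ne u'$ is four times the
average, over all partitions $\cU=\cU_1\sqcup\cU_2$, of the sum over $u\in\cU_1$
and $u'\in\cU_2$. Fix a partition, and call the corresponding sum $\Sigma'$.

Put $R=\lfloor L^{1/4}\rfloor$, and let $\cN$ be the set of products of $R$
distinct primes from each $\cY_i$. Call $N,N'\in\cN$ \emph{neighbors} if
$N=N_0s$ and $N'=N_0s'$ with $s,s'\in\cS$ coprime. Then $|N|\asymp|N'|$. Each
$N$ has $\nu=\prod_iR(\#\cY_i-R)$ neighbors. We have
\[
\nu\le S^2,\qquad\sigma:=\nu/S\ge L^{99}.
\]
Every coprime pair $s,s'$ arises from the same number $\iota$ of pairs of
neighbors, and $\iota\ge\nu\,\#\cN/(\#\cS)^2$.

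A \emph{vertex} is a triple $v=(N,z,u)$ with $N\in\cN$, $z\in\OO^2$ primitive
and $u\in\cU$. We define a matrix $\Gamma$, whose rows are the vertices with
$u\in\cU_1$ and whose columns are those with $u\in\cU_2$, by
\[
\Gamma(v,v')=\kappa\Bigl(\frac{\det(z,z')-a(Nu-N'u')}{N_0}\Bigr)
\]
if $N,N'$ are neighbors and $N_0\mid\det(z,z')$. All other entries are $0$. A
nonzero entry has
\begin{equation}
\label{range}
|\det(z,z')|\ll|N|U.
\end{equation}
Put $f(v)=f_1(z_1/Nu)f_2(z_2)$ if $Nu\mid z_1$, and $f(v)=0$ otherwise.

Given a nonzero term of $\Sigma'$ and a choice of $N_0$, set
\[
z=(Nun_1,\ n_2'),\qquad z'=(N'u'n_1',\ n_2).
\]
Then $\det(z,z')=N_0(kn-k'n')$. The element $kn-k'n'$ is not divisible by $u$,
and it has norm $\ll SU$, which is less than $W$. So it has no rough divisor
other than a unit. It follows that $z$ and $z'$ are primitive, and that
$\Gamma(v,v')=\kappa(\Delta)$. Therefore
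$\iota\Sigma'=\sum f(v)\Gamma(v,v')f(v')$. We will prove that
\begin{equation}
\label{goal}
\sum_{v,v'}f(v)\Gamma(v,v')f(v')\ll\sigma\,\#\cN\,UxL^{-44}.
\end{equation}
This gives $\Sigma'\ll(\#\cS)^2U^2GL^{-44}\ll G(\#\cK)^2L^{-43}$, and so
Theorem~\ref{bilinear} will follow.

\section{Random submatrices}
\label{random}

The support of $f$ is restricted by the condition $u\mid z_1$. In this section
we bound $\Gamma$ with that condition dropped, and then show that the condition
selects an essentially random submatrix.

Divide the vertices into \emph{blocks} according to $u$ and the line spanned by
$z$ modulo $u$. Let $\Pi_I$ be the projection onto a block $I$. For a finite
matrix $A$ whose rows and columns are among those of $\Gamma$, put
\[
\tn{A}=\frac{\|A\|}U+\max_I\frac{\|\Pi_IA\|}{\sqrt U}
+\max_{I'}\frac{\|A\Pi_{I'}\|}{\sqrt U}+\max_{I,I'}\|\Pi_IA\Pi_{I'}\|.
\]

\begin{lem}
\label{sample}
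Suppose that $A$ has at most $n$ rows and at most $n$ columns. Independently for
each $u\in\cU$, select at most one block belonging to $u$, each with probability
at most $1/U$. Let $X$ be the submatrix of $A$ on the selected blocks. For
$r\ge\log 2n$ we have $(\mathbb E\|X\|^{2r})^{1/2r}\ll r\tn A$.
\end{lem}
\begin{proof}
Write $X=\Pi A\Pi'$, and let $t\ge1$. For a fixed matrix $B$, the matrix
$B^*\Pi B$ is a sum of independent terms indexed by $\cU_1$, and its mean has
norm at most $\|B\|^2/U$. By Theorem~\ref{chernoff},
\[
\|\Pi B\|^2\le6\|B\|^2/U+t\max_I\|\Pi_IB\|^2
\]
outside an event of probability $n2^{-t}$. The same holds for $\Pi'$ acting on
the right. Apply the latter statement to $A$ and to each nonzero $\Pi_IA$. Then
fix $\Pi'$ and apply the former to $B=A\Pi'$. We get $\|X\|\le6t\tn A$ outside
an event of probability $3n^22^{-t}$. Now integrate over $t$.
\end{proof}

Put $V=\exp(L^{1/3})$, so that $\#\cN$, $U$ and all $|N|$ are $V^{o(1)}$. Let
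$\tau:\OO^2\to K_\infty$ and $\xi:\OO^2\to\OO$ be linear forms. A prime $\varpi$
\emph{marks} $z$ if $\xi$ is nonzero modulo $\varpi$ and $\varpi\mid\xi(z)$. Let
$\Omega(\tau,\xi)$ be the set of vertices with
\[
|z_1|,|z_2|\le V,\qquad|N|/2\le|\tau(z)|\le8|N|,
\]
for which every prime factor of $N$ marks $z$. For $j\in\{1,2\}$, call a vertex
\emph{$j$-thin} for $\tau$ if there are a nonzero $y\in\OO^2$ and a divisor $t$
of $N$ with $|t|\le Q$ such that
\[
(N/t)\mid\det(z,y),\qquad|\det(z,y)|\le U^{1/4}|N|,\qquad
|\tau(y)|\le jU^{-3/4}|N|.
\]

\begin{lem}
\label{local}
Let $A$ be the restriction of $\Gamma$ to $\Omega(\tau,\xi)$, and let $A^\circ$
be its further restriction to the vertices that are not $1$-thin. Uniformly in
$\tau$ and $\xi$, we have $\tn A\ll Q^9$ and $\tn{A^\circ}\ll\sigma L^{-49}$.
\end{lem}
\begin{proof}
Write $\Gamma=\Gamma_0-\Gamma_w$, according to $\kappa=1_0-w$. We count the
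entries in a row $v=(N,z,u)$. The counts for a column are the same. Put
$\cL_n=\{y:n\mid\xi(y)\}$, and use Lemma~\ref{lattice} with
\[
\ell_1(y)=\tau(y)/N,\qquad\ell_2(y)=\det(z,y)/(Nu).
\]
On $\OO^2$ their determinant has absolute value $\asymp1/(|N|U)$. By
\eqref{range}, a nonzero entry in the row has $\|z'\|\ll1$.

Fix a neighbor $N'$ that occurs in $\Omega(\tau,\xi)$. On $\cL_{N'}$ we have
$T\asymp U$. On the sublattice cut out by a line modulo $u'$ we have
$T\asymp1$. So there are $O(U)$ possible $z'$, and $O(1)$ of them in a given
block. In $\Gamma_0$, the values of $N'$ and $z'$ determine $u'$. Thus a row of
$\Gamma_0$ has $O(\nu U)$ nonzero entries, a row of $\Gamma_w$ has $O(\nu U^2)$,
and each has $O(\nu)$ in a given block. The entries of $\Gamma_w$ are
$O(Q^8/U)$. Schur's test now gives $\tn A\ll Q^9$. It also shows that $\Gamma_w$
contributes $O(Q^9U^{-1/2})=O(1)$ to the last three terms of $\tn{A^\circ}$.

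From now on, suppose that $v$ is not $1$-thin. On $\cL_{N_0}$ we have
$T\asymp SU$ and $\lambda\gg U^{-3/4}$. So $\cL_{N_0}$ has a basis, of
determinant $N_0$, in which the vectors with $\|y\|\ll1$ lie in a box
\begin{equation}
\label{box}
|y_1|\le H_1,\quad|y_2|\le H_2,\qquad H_1H_2\asymp SU,\quad
H_1,H_2\gg U^{1/4}.
\end{equation}

We next improve the counts for $\Gamma_0$. Its nonzero entries satisfy
\begin{equation}
\label{edge}
\det(z,z')=a(Nu-N'u').
\end{equation}
Let $z',z''$ give two such entries with the same $N'=N_0s'$, and let $\varpi$ be
a prime factor of $s'$. By \eqref{edge}, $\det(z,z')$ and $\det(z,z'')$ are
congruent and nonzero modulo $\varpi$. The vectors $z',z''$ lie on one line
modulo $\varpi$, so they are congruent. Hence $z'-z''\in s'\cL_{N_0}$. By
\eqref{box} there are $O(U/S)$ choices for $z'$, and the row has $O(\sigma U)$
nonzero entries.

Suppose instead that $(N',z',u')$ and $(N'',z'',u')$ give two such entries in
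the same block. The same reasoning modulo $u'$ shows that $y=(z'-z'')/u'$ lies
in $\OO^2$. Now $\det(z,y)=a(N''-N')$ has norm $\ll|N|$, and it is divisible by
$N/t$ for some $t$ with $|t|\ll S^2$. Also $|\tau(y)|\ll|N|/U$. As $v$ is not
$1$-thin, $y=0$, and the two entries coincide. So the row has at most one
nonzero entry in each block. By Schur's test, the last three terms of
$\tn{A^\circ}$ are $\ll\sqrt\sigma\le\sigma L^{-49}$.

Finally we bound $\|A^\circ\|$. Fix neighbors $N,N'$. Choose a linear form
$\ell$ with $\det(z,z')=\tau(z)\ell(z')-\ell(z)\tau(z')$. Group the vectors $z$
according to the position of $\ell(z)/\tau(z)$ in a grid of intervals or squares
of measure $U/|N|$. By \eqref{range}, each group of rows meets $O(1)$ groups of
columns, and conversely. It is enough to treat one such pair of groups. Its
vectors all lie in a box \eqref{box}, formed from one of its vertices. Insert
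the Fourier integral for $\kappa$, and use Parseval's identity in $u$ and in
$u'$. This bounds the norm by
\begin{equation}
\label{sup}
\sup_\theta|\widehat\kappa(\theta)|\cdot
\bigl\|\bigl(e(\theta\cdot(y_1y_2'-y_2y_1'))\bigr)_{y,y'}\bigr\|
=\sup_\theta|\widehat\kappa(\theta)|\cdot\|B_\theta\|^2.
\end{equation}
Here $y,y'$ run over the box, and $B_\theta$ is the matrix
$(e(\theta\cdot nn'))$ with $|n|\le H_1$ and $|n'|\le H_2$. The equality holds
because the first matrix is a tensor product.

Trivially $\|B_\theta\|^2\ll SU$. If $\theta$ is not major, then by Dirichlet's
theorem some $\theta_i$ is within $q^{-2}$ of a reduced fraction whose
denominator satisfies $Q<q\le(SU)^{1/d}/Q$. Fix all coordinates except the first
one of $n$ and the $i$th one of $n'$. Up to diagonal unitary factors, what
remains is the matrix $(e(\theta_ihh'))$, with integers $h\ll h_1=H_1^{1/d}$ and
$h'\ll h_2=H_2^{1/d}$. By Vinogradov's bilinear bound (\cite{IK}, Chapter 13),
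its squared norm is
\[
\ll(h_1h_2/q+h_1+h_2+q)\log2q\ll h_1h_2L/Q.
\]
Reassembling these pieces gives $\|B_\theta\|^2\ll SUL/Q$. By \eqref{kappa}, the
quantity \eqref{sup} is $\ll SUL/Q$. Each $N$ has $\nu$ neighbors, so
$\|A^\circ\|/U\ll\nu SL/Q\ll1$.
\end{proof}

Let $X(\tau,\xi)$ and $X^\circ(\tau,\xi)$ be the restrictions of $A$ and
$A^\circ$ to the vertices for which $u$ also marks $z$. Put
$r=\lfloor L^{1/2}\rfloor$. The next lemma transfers Lemma~\ref{sample} to forms
$\xi$ of the size that we will meet.

\begin{lem}
\label{transfer}
Fix $\tau$. Among the forms $\xi$ whose two coefficients have norm at most
$VM_1$, all but a proportion $O(e^{-r})$ satisfy
\begin{equation}
\label{good}
\|X(\tau,\xi)\|\le Q^{10},\qquad\|X^\circ(\tau,\xi)\|\le\sigma L^{-48}.
\end{equation}
\end{lem}
\begin{proof}
We treat $X^\circ$, as the argument for $X$ is the same. First choose $\xi$
uniformly modulo the product of all primes in the sets $\cY_i$ and $\cU$. Its
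reduction modulo the primes in the $\cY_i$ determines $A^\circ$. Its reductions
modulo the primes of $\cU$ then select blocks as in Lemma~\ref{sample}. There
are $V^{O(1)}$ possible vertices, so Lemmas~\ref{sample} and~\ref{local} give
\[
\mathbb E\,{\rm tr}\bigl((X^\circ X^{\circ*})^r\bigr)
\le V^{O(1)}\bigl(O(r)\sigma L^{-49}\bigr)^{2r}.
\]
The trace is a sum over $V^{O(r)}=x^{o(1)}$ closed paths. Each term is a number
of size $e^{O(r)}$, independent of $\xi$, times the indicator function of a
condition on $\xi$ modulo $O(rR)$ primes. The product of these primes has norm
$\exp(O(L^{3/4}\log L))=x^{o(1)}$. Since $M_1\gg x^{1/5}$, the average of this
indicator over the forms in the lemma differs from its expectation by
$O(x^{-1/20})$. So the displayed bound also holds for that average, up to an
error $o(1)$. Markov's inequality completes the proof.
\end{proof}

We must also check that thin vertices are rare.

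\begin{lem}
\label{thin}
Let $\tau(y)=y_1/(UM_1)^{1/d}$. The support of $f$ contains
$O(\#\cN\,Q^3U^{1/2}x)$ vertices that are $2$-thin for $\tau$.
\end{lem}
\begin{proof}
Fix $N$ and $t$, and let $y$ be as in the definition. Since $N\mid z_1$ and $z$
is primitive, $N/t$ divides $y_1$. Divide the first coordinates of $z$ and $y$
by $N/t$, and call the results $z$ and $y$ again. The new $z$ is primitive and
determines the vertex. With $M=|t|UM_1$, we have
\[
|z_1|\asymp M,\quad|z_2|\asymp M_2,\quad|y_1|\le2U^{1/4}|t|M_1,\quad
|\det(z,y)|\le U^{1/4}|t|.
\]
These force $y_1\ne0$, and they leave $O(1+|y_1|M_2/M)$ choices for $y_2$. For
each $y$, Lemma~\ref{lattice} leaves $O(MU^{1/4}|t|/|y_1|)$ choices for $z$.
Summing over $y_1$ gives
\[
\ll U^{1/4}|t|\bigl(ML+U^{1/4}|t|M_1M_2\bigr)\ll Q^2U^{1/2}x.
\]
There are $O(Q)$ choices for $t$.
\end{proof}

We can now complete the bilinear estimate.

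\begin{proof}[Proof of Theorem~\ref{bilinear}]
We have to prove \eqref{goal}. Take $\tau$ as in Lemma~\ref{thin}, and take
$\xi(y)=y_1$. On the support of $f$ we have $|N|\le|\tau(z)|\le4|N|$. Divide
this support into \emph{cells} according to the position of $z_2/z_1$ in a grid
of intervals or squares of measure $M_1^{-2}$. By \eqref{range}, the matrix
$\Gamma$ joins only equal or adjacent cells.

In each nonempty cell choose a vector $z^0$. Choose $z^1$ with
$\det(z^0,z^1)=1$ and $|z^1_1|\ll|z^0_1|$. Every vector of this cell or an
adjacent one is $z=jz^0+hz^1$, where $h=\det(z^0,z)$ and
$j=(z_1-hz_1^1)/z_1^0$ have norm $V^{o(1)}$. Pass to the coordinates $(j,h)$,
which does not change $\Gamma$. In these coordinates $\xi$ has the coprime
coefficients $z_1^0,z_1^1$, of norm at most $VM_1$, and the coefficients of
$\tau$ have absolute value at most $V^{o(1)}$.

Fix in advance a set of $V^{O(1)}$ linear forms that approximates, to within
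$V^{-10}$ in each coefficient, every form with coefficients of absolute value at
most $V$. Let $\tau_0$ be a member that approximates $\tau$. The vertices of our
cell and the adjacent ones then occur in $X(\tau_0,\xi)$. Suppose that one of
them is $1$-thin for $\tau_0$, with witness $y$. If $\tau_0$ has coefficients
$c_1,c_2$, then
\[
\tau_0(z)y=\tau_0(y)z+\det(z,y)(-c_2,c_1).
\]
So $y$ has coordinates of norm at most $V$, and the vertex is $2$-thin for
$\tau$.

Call the cell \emph{exceptional} if \eqref{good} fails for its $\xi$ and some
member of the fixed set. By Lemma~\ref{transfer}, this allows
$V^{O(1)}M_1^2e^{-r}$ pairs $(z_1^0,z_1^1)$. Each pair determines $z_2^0$ modulo
$z_1^0$, so it comes from $O(M_2/M_1)$ cells. A cell contributes at most
$V^{O(1)}$ to \eqref{goal}. The exceptional cells therefore contribute
$xV^{O(1)}e^{-r}$, which is negligible.

Let $f^\flat$ be the part of $f$ on the $2$-thin vertices. Apply \eqref{good} in
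each remaining cell, and sum by Cauchy's inequality. The result is
\[
\ll\sigma L^{-48}\|f\|_2^2+Q^{10}\|f^\flat\|_2\|f\|_2.
\]
We have $\|f\|_2^2\ll\#\cN\,UxL^4$, and
$\|f^\flat\|_2^2\ll\#\cN\,Q^3U^{1/2}xL^4$ by Lemma~\ref{thin}. For large $C$
this proves \eqref{goal}.
\end{proof}

\section{Galois theory}
\label{galois}

Let $E$, $K$ and $P$ be as in Theorem~\ref{main}, and let $\OO$ be the ring of
integers of $K$. It has class number one because $E$ is defined over $\Q$. By
Deuring's theorem (\cite{Silverman}, Chapter II), there are a positive multiple
$m$ of $6$ and a homomorphism $\epsilon:(\OO/m)^\times\to\OO^\times$ such that
the Frobenius endomorphism at a prime $\pi\nmid m$ is $\epsilon(\pi)\pi$. We
have $\epsilon(\zeta)=\zeta^{-1}$ for units $\zeta$, and
$\epsilon(\bar u)=\overline{\epsilon(u)}$. If $|\pi|=p$ and $\epsilon(\pi)=1$,
then $\#E(\F_p)=|\pi-1|$. If $p\nmid m$ is a good prime that is inert in $K$,
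then $\#E(\F_p)=p+1$.

Our first task is to find a residue class in which $\#E(\F_p)$ has no forced
prime factor.

\begin{lem}
\label{class}
If $E(K)$ is torsion-free, there is a $u\in\ker\epsilon$ with $u-1$ coprime to
$m$.
\end{lem}
\begin{proof}
Let $\mathfrak q\mid m$ be prime. If all of $\ker\epsilon$ were congruent to $1$
modulo $\mathfrak q$, then every Frobenius would fix $E[\mathfrak q]$, contrary
to the hypothesis. In particular no prime has norm $2$. So $2$ is inert, and
$\epsilon=\epsilon_2\epsilon_3$, where $\epsilon_2$ has order $2$ and
$\epsilon_3$ has order dividing $3$. The latter is trivial unless $D=3$.

The factor of $(\OO/m)^\times$ at $\mathfrak q$ is the product of its $2$-part,
its $3$-part and a remaining part. Choose a component of $u$ in each part,
taking it $\not\equiv1\pmod{\mathfrak q}$ whenever possible. We call such
choices \emph{admissible}. We now adjust them so that
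$\epsilon_3(u)=\epsilon_2(u)=1$.

If $\epsilon_3$ is nontrivial at the prime above $3$, then every choice in the
$3$-part there is admissible, and we can arrange that $\epsilon_3(u)=1$. We can
also do so if $\epsilon_3$ is nontrivial at two other primes, since at each of
them admissible choices give both primitive cube roots of unity. Otherwise, if
$\epsilon_3\ne1$, it is nontrivial at a single prime $\mathfrak q\nmid3$. By
symmetry $\mathfrak q$ is inert, and $\mathfrak q\ne(2)$ by the first paragraph.
In this case we set the $3$-part at $\mathfrak q$ equal to $1$.

If $\epsilon_2$ is nontrivial at $(2)$, or at a prime of norm $1$ modulo $4$,
then admissible choices give both signs. Otherwise $\epsilon_2$ is a product of
Legendre symbols at primes of norm $3$ modulo $4$. Their number is odd, since
$\epsilon_2(-1)=-1$. If all had norm $3$ there would be just one, contrary to
the first paragraph. So one of them, $\mathfrak q'$, has norm greater than $3$.
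We set the $2$-part at $\mathfrak q'$ equal to $1$ or $-1$, as needed.

We have made at most two inadmissible choices. The prime $\mathfrak q$ is odd
and inert, so its $2$-part is still nontrivial modulo $\mathfrak q$. The prime
$\mathfrak q'$ has degree one and $(\OO/\mathfrak q')^\times$ is not a
$2$-group, so one of its other parts is still nontrivial modulo $\mathfrak q'$.
\end{proof}

\begin{rem}
If $E(K)$ has torsion, then it contains $E[\mathfrak q]$ for some prime
$\mathfrak q$, and $\OO^\times$ maps onto $(\OO/\mathfrak q)^\times$. It also
contains $E[\bar{\mathfrak q}]$, so by the Weil pairing $\mathfrak q$ is not an
odd split prime. For $D\ge11$ no $\mathfrak q$ remains. For $y^2=x^3+B$ only
$(2)$ and $(\sqrt{-3})$ remain, and these require $B$ to be a cube or a square
in $K$. This justifies the examples that follow Theorem~\ref{main}.
\end{rem}

For large primes $\ell$, Deuring's theorem shows that $\Gal(\bar K/K)$ acts on
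$E[\ell]$ through all of $(\OO/\ell)^\times$. By the theorem of Bashmakov and
Ribet \cite{Ribet}, for large $\ell$ the preimages of $P$ under multiplication
by $\ell$ generate an extension of $K(E[\ell])$ with group $E[\ell]$.

We treat at the same time the torus $\T:x^2-5y^2=1$ and the point $P=(3/2,1/2)$.
We need three facts from Cubre and Rouse \cite{CR}. If $p$ is odd and
$p\equiv\pm2\pmod5$, then $\T(\F_p)$ is cyclic of order $p+1$. If the order of
$P$ in $\T(\F_p)$ is a multiple of $4$, then it equals $Z(p)$. Finally,
$\Gal(\bar\Q/\Q)$ acts on the $\ell$ preimages of $P$ through the full affine
group of $\Z/\ell\Z$.

\begin{lem}
\label{split}
Let $\mathcal G$ be $E$ or $\T$, and let $\ell\le X$ be a sufficiently large
prime. The number of good primes $p\le X$ for which $\ell$ divides
$\#\mathcal G(\F_p)$ exactly once and $P\in\ell\mathcal G(\F_p)$ is
\[
\ll\frac{X}{\ell^2\log X}+\ell^2X^{31/32}.
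\]
\end{lem}
\begin{proof}
We may ignore $p=\ell$ and a fixed finite set of primes. In each of three cases
we give a transitive Galois set on which Frobenius has at least $\ell(\ell-1)$
fixed points.

For $\T$, take the pairs $(P_0,P_1)$ with $P_0$ of order $\ell$ and
$\ell P_1=P$. All of them are defined over $\F_p$.

For $E$ and $p$ inert, take the pairs with $\OO P_0=E[\ell]$ and $\ell P_1=P$. A
point of order $\ell$ in $E(\F_p)$ generates $E[\ell]$ over $\OO$. This is clear
if $\ell$ is inert, and if $\ell$ splits it holds because Frobenius interchanges
the two $\OO$-stable lines. So $\ell(\ell-1)$ pairs are defined over $\F_p$.

For $E$ and $p$ split, work over $K$ at a prime above $p$. Then $E(\F_p)[\ell]$
is an $\OO$-module of order $\ell$, so it is $E[\varpi]$ for one of the two
primes $\varpi$ of norm $\ell$. Take the pairs with $\OO P_0=E[\varpi]$ and
$\varpi P_1=P$. All of them are defined over $\F_p$. Multiplication by
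$\bar\varpi$ maps the previous set onto this one.

Transitivity follows from the facts quoted above. The field of definition of one
pair has degree $n\le2\ell^4$, and it is unramified outside $\ell$ and a fixed
finite set. So the logarithm of its absolute discriminant is $O(n\log\ell)$
(\cite{Serre}, Section 1). Each $p$ that we are counting lies under at least
$\ell(\ell-1)$ primes of norm $p$ in this field. Now apply \eqref{pit}.
\end{proof}

\section{Density computations}
\label{density}

We return to a general ring $\OO$ as in Section~\ref{back}, and use
Theorem~\ref{bilinear} to produce primes.

\begin{lem}
\label{primes}
Let $a=\pm1$, let $m$ be a positive multiple of $6$, let $c$ be a positive
divisor of $m$, and let $b\in\OO$ with $b(cb+a)$ coprime to $m$. There is a
$\gamma>0$ with the following property. For every $Y_0\ge m$, and all $x$ that
are large in terms of $Y_0$, there are at least $\gamma x/(L\log Y_0)$ primes
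\[
\pi=cnq+a,\qquad|\pi|\le x/\gamma,
\]
where $nq\equiv b\pmod m$, $q$ is a prime with $|q|>x^{1/2}$, and
$|n|\le x^{1/100}$ is squarefree with no prime factor up to $Y_0$. If $\OO=\Z$,
then $n$ and $q$ are positive.
\end{lem}
\begin{proof}
Implied constants in this proof do not depend on $Y_0$. Consider the ideals
whose norm is squarefree, is at most $x^{1/200}$, and has no prime factor in
$[1,Y_0]\cup[L^{100},W]$. Let $\mathcal H$ contain one generator of each,
positive if $d=1$. By Mertens' theorem and the standard lower bound for
logarithmic sums of multiplicative functions,
\begin{equation}
\label{mertens}
\sum_{h\in\mathcal H}1/|h|\gg L/\log Y_0.
\end{equation}
Given a scale, $k\in\cK$ and $h\in\mathcal H$, put
\[
\mathcal A_{k,h}(F)=\sum_qF(ckhq+a)\log|q|.
\]
Here $q$ runs over the primes, positive if $d=1$, with $G<|hq|\le2G$ and
$hq\equiv b\pmod m$. Let $\mathcal B_k(F)$ be the sum of $F(n)$ over
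$|ck|G<|n|\le2|ck|G$. For $|n|>x^{1/5}$, Vaughan's identity reads
$\rho\Lambda=\Lambda_1+\Lambda_2$. Here $\Lambda_2$ is the convolution of
$\alpha$ and $\beta$ over ideals, and
\[
\Lambda_1(n)=\rho(n)\sum_{(l)\mid n,\ |l|\le x^{2/5}}(c_l+c_l'\log|n|),
\qquad c_l,c_l'\ll L.
\]

We first evaluate $\mathcal A_{k,h}(\Lambda_1)$. Only rough $l$ occur. No prime
factor of $mkh$ divides $ckhq+a$. For $l$ coprime to $h$, we detect the
roughness of $ckhq+a$ by the fundamental lemma, with level $x^{1/20}$ and
relative error $O(\exp(-\sqrt L))$. The resulting moduli have norm
$\ll x^{9/20}$, while $G/|h|\ge x^{0.99}$, so the Bombieri--Vinogradov theorem
applies. The local density attached to $l$ is
\[
\frac1{\varphi(l)}\prod_{|\varpi|\le W,\ \varpi\nmid mkh}
\Bigl(1-\frac1{|\varpi|-1}\Bigr),
\]
where the product is over prime ideals. In $\mathcal B_k(\Lambda_1)$, the same
sieve and a count of lattice points give the local density
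$|l|^{-1}\prod_{|\varpi|\le W}(1-1/|\varpi|)$. For rough $l$ we have
$\varphi(l)=|l|(1+O(L/W))$. The rough $l$ that are not coprime to $h$ have
$\sum1/|l|\ll L^2/W$. After partial summation we obtain
\[
\mathcal A_{k,h}(\Lambda_1)=\frac{\gamma_{k,h}}{|ckh|}\mathcal B_k(\Lambda_1)
+O\Bigl(\frac G{|h|L}\Bigr),
\]
where $\gamma_{k,h}\gg1$ is a fixed positive multiple of the ratio of the two
products. Now $\mathcal B_k(\rho\Lambda)\gg|ck|G$ by the prime ideal theorem.
Lemma~\ref{twist}, applied to the variable of $\alpha$, gives
$\mathcal B_k(\Lambda_2)\ll x/L$. Hence
$\mathcal A_{k,h}(\Lambda_1)\gg G/|h|$.

There are $\asymp(\log L)^{J+1}$ scales, and each has
$G\,\#\cK\asymp x(\log L)^{-J-1}$. By \eqref{mertens}, the sum of
$\mathcal A_{k,h}(\Lambda_1)$ over all scales, $k$ and $h$ is
$\gg xL/\log Y_0$.

Up to a constant factor, $\Lambda_2$ agrees in our range with a sum of $O(L)$
functions $g$ as in Section~\ref{det}. The element $t=chq$ has norm $\ll G$, and
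it determines $h$ and $q$. By Cauchy's inequality and Theorem~\ref{bilinear},
each scale has
\[
\sum_{k,h}\mathcal A_{k,h}(\Lambda_2)\ll L^2\cdot G\,\#\cK\,L^{-10}.
\]
So the sum of $\mathcal A_{k,h}(\rho\Lambda)$ over all scales, $k$ and $h$ is
$\gg xL/\log Y_0$. An element $ckhq+a$ determines the scale and $k,h,q$, and it
has weight $O(L^2)$. Proper prime powers are negligible. The lemma follows with
$n=kh$.
\end{proof}

We will apply this in two ways. In the \emph{inert case}, $\OO=\Z$, $a=-1$, and
the class $cb-1$ modulo $m$ is chosen so that $\#\mathcal G(\F_p)=p+1$ for
$p=\pi$. In the \emph{split case}, $\mathcal G=E$, the ring $\OO$ and the
integer $m$ are as in Section~\ref{galois}, $a=c=1$, and $b+1\in\ker\epsilon$.

\begin{lem}
\label{index}
In either case, there is a set of primes $p$ of positive lower density for which
the index of $\langle P\rangle$ in $\mathcal G(\F_p)$ divides $c$. In the inert
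case these primes satisfy $p\equiv cb-1\pmod m$.
\end{lem}
\begin{proof}
Take the primes $\pi$ of Lemma~\ref{primes}. Discard the $O(x^{0.51})$ for which
$|\pi|$ or $|q|$ is not a rational prime. This leaves $\gg x/(L\log Y_0)$ primes
$p=|\pi|$, with an implied constant independent of $Y_0$. For these,
$\#\mathcal G(\F_p)=c|n||q|$.

If $|q|$ divides the index, then $P$ has order $j\le cx^{1/100}$ modulo $p$. The
point $jP$ has logarithmic height $O(j^2)$, so each $j$ accounts for $O(j^2)$
primes. We lose $O(x^{3/100})$ primes in this way.

If a prime factor $\ell$ of $|n|$ divides the index, then $\ell$ divides
$\#\mathcal G(\F_p)$ exactly once, and so $P\in\ell\mathcal G(\F_p)$. By
Lemma~\ref{split}, the number of such $p$ is
\[
\ll\sum_{Y_0<\ell\le x^{1/100}}\Bigl(\frac x{\ell^2L}+\ell^2x^{31/32}\Bigr)
\ll\frac x{Y_0L}+x^{0.999}.
\]
Fix $Y_0$ sufficiently large. Then $\gg x/L$ primes $p\le x/\gamma$ remain for
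all large $x$, and for them the index divides $c$.
\end{proof}

The result on Fibonacci numbers now follows quickly.

\begin{proof}[Proof of Theorem~\ref{fib}]
Use the inert case with $\mathcal G=\T$, $m=60$, $c=4$ and $b=17$. The resulting
primes satisfy $p\equiv7\pmod{60}$, and the index of $\langle P\rangle$ divides
$4$. The two halves of $P$ are $\pm(\sqrt5/2,\sqrt5/10)$, and they are not
defined over $\F_p$. Since $\T(\F_p)$ is cyclic, the index is odd. So $P$ has
order $p+1$. This is a multiple of $4$, and therefore $Z(p)=p+1$.
\end{proof}

We finish with the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
In case (1), take $u$ from Lemma~\ref{class}, and apply the split case of
Lemma~\ref{index} with $b=u-1$. This gives $i(p)=1$.

In case (2), let $m$ be $48$ times the product of the odd primes that occur in
$D$, $A^2-4B$ or $x_0$. The classes modulo $m$ correspond, up to squares, to the
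characters of the subgroup of $\Q^\times/\Q^{\times2}$ generated by $-1$ and the
primes dividing $m$. By hypothesis, no product of an odd number of $A^2-4B$,
$x_0$ and $-D$ equals $1$ or $-3$ in this group. So there is a reduced class $r$
modulo $m$ such that, modulo the primes in this class, these three numbers are
nonsquares and $-3$ is a square. Then $r\equiv1\pmod3$. After multiplying $r$ by
a square, we may assume that $r\not\equiv-1$ modulo $16$ and modulo each prime
factor $\ell\ge5$ of $m$. Write $r+1=cb$ with $c\in\{2,4,8\}$ and $b$ coprime to
$m$.

By the inert case of Lemma~\ref{index}, $i(p)$ is a power of $2$ for a set of
primes $p\equiv r\pmod m$ of positive lower density. Since $A^2-4B$ is a
nonsquare modulo $p$, the group $E(\F_p)$ has just one point of order $2$. So
$2E(\F_p)$ is its only subgroup of index $2$. By the duplication formula, every
nonzero point of $2E(\F_p)$ has a square $x$-coordinate. Since $x_0$ is a
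nonsquare, $P\notin2E(\F_p)$, and $i(p)=1$.

For the last assertion we use the inert case again. For $D=1,2,3$, take
$(m,c,b)=(24,4,5)$, $(24,2,7)$ and $(6,6,1)$ respectively. For $D\ge7$, choose
$r\equiv1\pmod{12}$ that is a nonsquare modulo $D$ other than $-1$, and take
$(m,c,b)=(12D,2,(r+1)/2)$. In each case the primes congruent to $cb-1$ modulo
$m$ are inert in $K$, and Lemma~\ref{index} gives $i(p)\le c\le6$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Coleman} M. D. Coleman, \emph{A zero-free region for the Hecke
$L$-functions}, Mathematika \textbf{37} (1990), 287--304.

\bibitem{CR} P. Cubre and J. Rouse, \emph{Divisibility properties of the
Fibonacci entry point}, Proc. Amer. Math. Soc. \textbf{142} (2014), 3771--3785.

\bibitem{CT} Cureton and Thorner, preprint (2026), Theorem 1.1 and Corollary
1.2, as quoted in the introduction of \cite{Liu}.

\bibitem{GM} R. Gupta and M. R. Murty, \emph{Primitive points on elliptic
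curves}, Compositio Math. \textbf{58} (1986), 13--44.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility
and parity}, arXiv:2103.06853.

\bibitem{Hooley} C. Hooley, \emph{On Artin's conjecture}, J. Reine Angew. Math.
\textbf{225} (1967), 209--220.

\bibitem{Huxley} M. N. Huxley, \emph{The large sieve inequality for algebraic
number fields. III}, J. London Math. Soc. (2) \textbf{3} (1971), 233--240.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer.
Math. Soc., 2004.

\bibitem{LT} S. Lang and H. Trotter, \emph{Primitive points on elliptic curves},
Bull. Amer. Math. Soc. \textbf{83} (1977), 289--292.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over
number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in
short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

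\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for
${\rm GL}_2$}, Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem{OApd} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors},
preprint (2026), github.com/openai/math.

\bibitem{OAartin} OpenAI, \emph{Primitive roots for every admissible integer
base}, preprint (2026), github.com/openai/math.

\bibitem{Ribet} K. A. Ribet, \emph{Kummer theory on extensions of abelian
varieties by tori}, Duke Math. J. \textbf{46} (1979), 745--761.

\bibitem{Roskam} H. Roskam, \emph{A quadratic analogue of Artin's conjecture on
primitive roots}, J. Number Theory \textbf{81} (2000), 93--109.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{Sampling from large matrices:
an approach through geometric functional analysis}, J. ACM \textbf{54} (2007),
Art. 21.

\bibitem{Serre} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de
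densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Silverman} J. H. Silverman, \emph{Advanced topics in the arithmetic of
elliptic curves}, Springer, 1994.

\bibitem{Tropp} J. A. Tropp, \emph{User-friendly tail bounds for sums of random
matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\end{thebibliography}
\end{document}
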